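\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=30truemm,bottom=30truemm,left=35truemm,right=35truemm]{geometry}
\usepackage[colorlinks]{hyperref}

{\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{cor}[dfn]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Aut}{\operatorname{Aut}}
\renewcommand{\mod}{\operatorname{mod}}
\newcommand{\add}{\operatorname{add}}
\newcommand{\proj}{\operatorname{proj}}
\newcommand{\thick}{\operatorname{thick}}
\newcommand{\Kb}{\operatorname{K^b}}
\newcommand{\Db}{\operatorname{D^b}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\Fl}{\operatorname{Fl}}
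\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}

\begin{document}

\title[]{Mutation and Conjugation for Noncommutative Crepant Resolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Iyama--Wemyss mutation turns one noncommutative crepant resolution of a Gorenstein singularity into another, and it has been an open question whether it connects them all. We show that it does not. For every $d \geq 18$, the hypersurface $z^3=y_1\cdots y_d$ has two such resolutions that are not related by any sequence of mutations, and so does an isolated cyclic quotient singularity of dimension $d$. The obstruction is complex conjugation, which moves a spherical object coming from a lens space. The same object shows that, for $n \geq 36$, the braid group is not transitive on the full exceptional collections of the flag variety $\Fl_n$, and that the stability manifold of $\Fl_n$ is disconnected.
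\end{abstract}

\maketitle

\section{Introduction}

For a normal Gorenstein domain $R$, a \emph{noncommutative crepant resolution} (NCCR) is an algebra $\End_R(M)$, with $M$ a nonzero reflexive module, which is Cohen--Macaulay and of finite global dimension. Van den Bergh \cite{VdB} conjectured that all NCCRs of $R$ are derived equivalent. The standard source of such equivalences is the \emph{mutation} of Iyama--Wemyss \cite{IW}, which plays the role for NCCRs that flops play for minimal models. It is therefore a basic question whether any two NCCRs are connected by mutations. The answer is yes for complete local compound Du Val singularities \cite{Wemyss}. In higher dimensions, many natural families of NCCRs are known to be connected, for example for minimal nilpotent orbit closures \cite{Hara}, certain Hibi rings \cite{HN} and quasi-symmetric representations \cite{HH}.

We show that the answer is negative in general, already for quotients by finite abelian groups. For each $d\geq 18$, the ring
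\[
\bC[[y_1,\ldots,y_d,z]]/(z^3-y_1\cdots y_d)
\]
has an NCCR that cannot be reached from the skew group algebra, even when mutation at several summands at once is allowed. The same holds for an isolated cyclic quotient singularity of dimension $d$ (Corollary \ref{main cor}). The new NCCR is still derived equivalent to the skew group algebra, so this does not contradict Van den Bergh's conjecture. It shows that mutation alone cannot prove it.

Our starting point is an idea of August--Dugas \cite{AD}, which builds on \cite{Dugas}. The Nakayama automorphism of a weakly symmetric algebra acts trivially on the Grothendieck group, and it fixes every summand of every complex obtained from the algebra by mutation. Nevertheless, it can come from an automorphism exchanging two orthogonal spherical objects, and twisting by just one of these gives a silting complex that is not fixed. Skew group algebras of subgroups of $\SL_d$ are symmetric orders, so here the Nakayama automorphism is of no use. We replace it with complex conjugation. The two spherical objects become conjugate local systems on a triangulated lens space, whose poset of faces we embed in the McKay quiver. Most of the work lies in lifting the resulting silting complex to the skew group algebra, and in showing that its failure to be self-conjugate is still visible over $R$.

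The construction also applies to the conjecture of Bondal--Polishchuk \cite{BP} that mutations and shifts act transitively on full exceptional collections. This was disproved by Chang--Haiden--Schroll \cite{CHS}, who also suggested detecting orbits by invariance under an autoequivalence. Nordskova \cite{Nord} gave the first counterexample among smooth projective varieties, a weak Fano threefold, along with the first varieties whose stability manifolds are disconnected. Many more were then found by Ouchi--Yoshida \cite{OY}. We prove that both transitivity and connectedness fail for the variety $\Fl_n$ of complete flags in $\bC^n$ when $n\geq 36$ (Corollary \ref{flag cor}). To our knowledge, these are the first examples among homogeneous spaces. We have not tried to optimise either bound, and we do not settle the question for NCCRs in dimension three or for exceptional collections on $\bP^n$.

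\section{Preliminaries}

We work over $\bC$, and all modules are finitely generated right modules. We write $\add X$ for the category of summands of finite sums of copies of $X$, and $\thick X$ for the smallest triangulated subcategory that contains $X$ and is closed under summands. For subcategories $\mathcal X$ and $\mathcal Y$ of a triangulated category, $\mathcal X * \mathcal Y$ consists of the middle terms of triangles $X \to Z \to Y \to X[1]$ with $X \in \mathcal X$ and $Y \in \mathcal Y$. Finally, $[r]=\{1,\ldots,r\}$.

\subsection{Twisted Objects}

All of our algebras and varieties are obtained from ones over $\bQ$ by extending scalars and, in some cases, completing. Hence a field automorphism $\sigma \in \Aut(\bC)$ acts on them through coefficients. It induces an exact autoequivalence $\sigma^*$ of the associated categories of modules, sheaves and complexes. On a complex of projective modules, $\sigma^*$ applies $\sigma$ to the coefficients of the differentials. This functor is only semilinear, but it preserves the dimensions of Hom-spaces. The following terminology is modelled on \cite[\S 2.4]{AD}.

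\begin{dfn}
An object $X$ is \emph{$\sigma$-stable} if $\sigma^*X \cong X$. It is \emph{strongly $\sigma$-stable} if all of its indecomposable summands are $\sigma$-stable.
\end{dfn}

\subsection{Silting Reduction}

An object $T$ of a triangulated category is \emph{silting} if $\thick T$ is the whole category and $\Hom(T,T[i])=0$ for $i>0$. It is \emph{tilting} if this vanishing also holds for $i<0$.

\begin{prop}\cite[2.23, 2.27]{AI}\label{silting facts}
Let $A$ be a finite-dimensional algebra and $T \in \Kb(\proj A)$ a basic silting complex.
\begin{enumerate}
\item The classes of the indecomposable summands of $T$ form a basis of the Grothendieck group.
\item If $\Hom(T,X[i])=0$ for $i>c$ and $\Hom(X,T[i])=0$ for $i>0$, then $X$ lies in $\add T[-c] * \cdots * \add T[-1] * \add T$.
\end{enumerate}
\end{prop}

We need the following case of silting reduction. The finiteness hypotheses in \cite{IY} hold here because Hom-modules are finitely generated over $R$ and the complexes are bounded.

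\begin{thm}\cite[3.7]{IY}\label{reduction}
Let $\Lambda$ be a module-finite algebra over a complete local noetherian ring $R$, let $Q \in \proj \Lambda$, and put $\cU=\Kb(\proj \Lambda)/\thick Q$. Up to additive closure, the quotient functor gives a bijection between silting complexes $T$ with $Q \in \add T$ and silting objects of $\cU$.
\end{thm}

\subsection{Iyama--Wemyss Mutation}

Let $R$ be a complete local normal Gorenstein domain, and write $(-)^\vee=\Hom_R(-,R)$. A reflexive module $M$ is \emph{modifying} if $\End_R(M)$ is maximal Cohen--Macaulay. Thus $M \neq 0$ gives an NCCR when it is modifying and $\End_R(M)$ has finite global dimension.

\begin{dfn}\cite[\S 6]{IW}
Let $M$ be modifying and $0 \neq N \in \add M$. The \emph{right mutation} of $M$ is $\mu^+_N(M)=N \oplus K$, where $K$ is the kernel of a right $\add N$-approximation of $M$. The \emph{left mutation} is $\mu^-_N(M)=(\mu^+_{N^\vee}(M^\vee))^\vee$. Both are well defined up to additive closure.
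\end{dfn}

\begin{thm}\cite[\S 6]{IW}\label{IW facts}
The modules $\mu^\pm_N(M)$ are modifying, and they give NCCRs if $M$ does. The operations $\mu_N^+$ and $\mu_N^-$ are mutually inverse up to additive closure.
\end{thm}

\subsection{Exceptional Collections and Stability}

Let $X$ be a smooth projective variety. A sequence $\cE=(E_1,\ldots,E_m)$ in $\Db(X)$ is a \emph{full exceptional collection} if it generates $\Db(X)$, each $\RHom(E_i,E_i)$ is $\bC$, and $\RHom(E_j,E_i)=0$ for $j>i$. The braid group acts on such collections by mutation, where a generator replaces an adjacent pair $(E,E')$ with
\[
\bigl(\operatorname{cone}(\RHom(E,E')\otimes E \to E'),\ E\bigr).
\]
By a \emph{braid orbit} we mean an orbit under these mutations together with shifts of the individual objects.

When a full exceptional collection exists, $K_0(X)$ is a lattice. We write $\Stab(X)$ for the manifold of stability conditions $(Z,\mathcal P)$ with the support property on this lattice. We use two facts about it.

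\begin{thm}\label{stab facts}
\begin{enumerate}
\item \cite[6.4]{Bridgeland} Two stability conditions with the same central charge are equal if their slicings are at distance less than $1$.
\item \cite[3.14, 3.16]{Macri} Suitable shifts of the members of a full exceptional collection are the simple objects of the finite length heart of a bounded t-structure. In particular, sending each of them to $\sqrt{-1}$ defines a stability condition.
\end{enumerate}
\end{thm}

\section{Mutation Theory for Stable Objects}

In this section we check that $\sigma$-stability is preserved by each of the operations above. We then give a criterion for lifting silting complexes from a quotient algebra.

\subsection{Initial Observations}

The first argument is the one used in \cite[3.1]{AD}.

\begin{prop}\label{stable is strong}
Let $A$ be a finite-dimensional algebra whose indecomposable projective modules are $\sigma$-stable. If $T \in \Kb(\proj A)$ is silting and $\add \sigma^*T=\add T$, then $T$ is strongly $\sigma$-stable.
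\end{prop}

\begin{proof}
The functor $\sigma^*$ permutes the isomorphism classes of indecomposable summands of $T$, and it acts trivially on the Grothendieck group. By Proposition \ref{silting facts}(1) these summands have distinct classes, so the permutation is trivial.
\end{proof}

The next result is an analogue of \cite[2.1]{Dugas}.

\begin{prop}\label{IW stable}
If $M$ is a strongly $\sigma$-stable modifying module, then every mutation $\mu^\pm_N(M)$ is strongly $\sigma$-stable.
\end{prop}

\begin{proof}
We treat $\mu^+_N$, as the other case is symmetric. Approximations may be chosen one summand at a time, so we can assume that $M=N \oplus X$ with $X$ indecomposable and not in $\add N$. Since $\sigma^*$ preserves $\add N$, $X$, approximations and kernels, it preserves $\add \mu_N^+(M)$. It is therefore enough to show that this category has at most one indecomposable object outside $\add N$.

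Let $Y$ be such an object. Then $N \oplus Y$ is modifying, and by Theorem \ref{IW facts},
\[
\add N \subseteq \add \mu^-_N(N \oplus Y) \subseteq \add \mu_N^-\mu_N^+(M)=\add (N \oplus X).
\]
The first inclusion is strict, since otherwise applying $\mu_N^+$ would give $Y \in \add N$. As $X$ is indecomposable, the second inclusion is an equality. Applying $\mu_N^+$ gives $\add(N \oplus Y)=\add \mu_N^+(M)$, which determines $Y$.
\end{proof}

Now let $X$ be a smooth projective variety with a full exceptional collection defined over $\bQ$. Then each $\sigma^*$ acts trivially on $K_0(X)$, and so it acts on $\Stab(X)$ by $(Z,\mathcal P) \mapsto (Z,\sigma^*\mathcal P)$. For $\tau \in \Stab(X)$, let $\Fix(\tau) \subseteq \Aut(\bC)$ be its stabiliser. For a full exceptional collection $\cE$, let $\Fix(\cE)$ be the group of those $\sigma$ for which every member of $\cE$ is $\sigma$-stable.

\begin{prop}\label{fix invariant}
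The group $\Fix(\cE)$ depends only on the braid orbit of $\cE$, and $\Fix(\tau)$ depends only on the connected component of $\tau$. Moreover, for each $\cE$ there is a $\tau$ with $\Fix(\tau)=\Fix(\cE)$.
\end{prop}

\begin{proof}
The first claim holds because mutations and shifts are invertible and commute with $\sigma^*$. For the second, note that $\sigma^*$ is an isometry on slicings. If $\sigma^*\mathcal P=\mathcal P$ and $(Z',\mathcal P')$ is a stability condition with $\mathcal P'$ at distance less than $1/2$ from $\mathcal P$, then $\mathcal P'$ and $\sigma^*\mathcal P'$ are at distance less than $1$. They are equal by Theorem \ref{stab facts}(1). Hence the fixed locus of $\sigma$ is open and closed.

Finally, let $\tau$ be obtained from $\cE$ as in Theorem \ref{stab facts}(2). Then $\sigma$ fixes $\tau$ exactly when $\sigma^*$ preserves its heart, that is, when $\sigma^*$ permutes the simple objects. These have distinct classes in $K_0(X)$, so such a permutation is trivial.
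\end{proof}

\subsection{Lifting Silting Complexes}

Let $\Lambda$ be as in Theorem \ref{reduction}, with an action of $\sigma$ that fixes an idempotent $e$. Put
\[
Q=e\Lambda, \qquad P=(1-e)\Lambda, \qquad A=\Lambda/\Lambda e\Lambda, \qquad \cU=\Kb(\proj\Lambda)/\thick Q,
\]
and assume that $A$ is finite-dimensional. The functor $F=-\otimes_\Lambda A$ sends $P$ to $A$ and $Q$ to $0$. It therefore induces a functor $\cU \to \Kb(\proj A)$, which we also call $F$. The following lemma is standard (cf.\ \cite[\S 3]{IY}), and we include its short proof.

\begin{lem}\label{hom in quotient}
Let $X,Y \in \Kb(\proj \Lambda)$. If $\Hom(X,Q[j])=0$ for $j>0$ and $\Hom(Q,Y[j])=0$ for $j \geq 0$, then $\Hom(X,Y) \to \Hom_\cU(X,Y)$ is bijective.
\end{lem}

\begin{proof}
For $Z \in \thick Q=\Kb(\add Q)$, brutal truncation gives a triangle $Z^{\geq 0} \to Z \to Z^{<0} \to Z^{\geq 0}[1]$. By hypothesis,
\[
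\Hom(X,Z^{<0})=0 \quad\text{and}\quad \Hom(Z^{\geq 0},Y)=\Hom(Z^{\geq 0}[-1],Y)=0.
\]
Thus every map $X \to Z$ factors through $Z^{\geq 0}$, and every composite $X \to Z \to Y$ vanishes. This proves injectivity. Next take a roof $X \leftarrow X' \to Y$ in which $X' \to X$ has cone $Z$. As $X \to Z$ factors through $Z^{\geq 0}$, we may refine the roof so that $Z=Z^{\geq 0}$. Then $Z[-1] \to X' \to Y$ is zero, and so $X' \to Y$ factors through $X$.
\end{proof}

\begin{prop}\label{lifting}
Suppose there is an exact sequence $Q_5 \to \cdots \to Q_1 \to P \to A \to 0$ with all $Q_i \in \add Q$. Let $T_0 \in \Kb(\proj A)$ be a silting complex with terms in degrees $-3,\ldots,0$. Then there is a silting complex $T \in \Kb(\proj \Lambda)$ such that
\begin{enumerate}
\item $Q \in \add T$ and $\add F(T)=\add T_0$;
\item $\Hom(T,\sigma^*T[i])=0=\Hom(\sigma^*T,T[i])$ for $i>3$.
\end{enumerate}
\end{prop}

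\begin{proof}
We first show that $F$ is fully faithful in a range. Let $K$ be the complex $Q_5 \to \cdots \to Q_1 \to P$, with $P$ in degree $0$. It is isomorphic to $P$ in $\cU$, and its only cohomology in degrees $\geq -4$ is $H^0(K)=A$. Since $Ae=0$, Lemma \ref{hom in quotient} gives
\[
\Hom_\cU(P,P[i]) \cong \Hom(P,K[i]) \qquad \text{for } i \geq -4.
\]
The right hand side is $A$ for $i=0$ and vanishes otherwise. As $F$ maps $\End_\Lambda(P)$ onto $A$, it follows that
\[
F \colon \Hom_\cU(P,P[i]) \to \Hom(A,A[i])
\]
is bijective for $i \geq -4$. It is also surjective for $i=-5$, since the target is zero.

Let $\cW[a,b] \subseteq \cU$ be the closure under extensions of the categories $\add P[j]$ with $a \leq j \leq b$. By the five lemma, if $X \in \cW[a,b]$ and $Y \in \cW[a',b']$, then
\begin{equation}\label{range}
\Hom_\cU(X,Y[i]) \to \Hom(FX,FY[i]) \ \text{ is } \
\begin{cases} \text{bijective} & \text{if } i \geq b-a'-4,\\ \text{surjective} & \text{if } i = b-a'-5. \end{cases}
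\end{equation}

A complex in $\Kb(\proj A)$ with terms in degrees $-j,\ldots,0$ is the cone of a map from an object of $\add A[j-1]$ to a complex with terms in degrees $1-j,\ldots,0$. For $j \leq 3$, induction and \eqref{range} show that it is isomorphic to the image of an object of $\cW[0,j]$. Lift each indecomposable summand of $T_0$ in this way, and let $U \in \cW[0,3]$ be the sum of the lifts. By \eqref{range}, $\Hom_\cU(U,U[i])=0$ for $i>0$.

To see that $U$ generates $\cU$, we claim that for $0 \leq j \leq 3$, every object $Y$ of $\add T_0[-j] * \cdots * \add T_0$ lifts to $\thick U \cap \cW[-j,3]$. This is clear for $j=0$. For $j>0$ there is a triangle
\[
T'[-j] \to Y \to Y' \to T'[1-j]
\]
with $T' \in \add T_0$, where by induction the last two terms lift to $\thick U \cap \cW[1-j,3]$. Since $3-(1-j)-5 \leq 0$, the last map lifts by \eqref{range}, and the claim follows. Proposition \ref{silting facts}(2) allows us to take $Y=A$ and $j=3$. Let $\widetilde Y$ be the resulting lift. By \eqref{range}, an isomorphism $FP \cong F\widetilde Y$ and its inverse lift to maps $P \to \widetilde Y \to P$, whose composite is the identity. Hence $P \in \thick U$, and $U$ is silting.

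Let $T$ correspond to $U$ under Theorem \ref{reduction}. Then (1) holds. Both $T$ and $\sigma^*T$ are silting complexes containing $Q$ in their additive closures, so Lemma \ref{hom in quotient} shows that the groups in (2) can be computed in $\cU$. There they vanish, because $U$ and $\sigma^*U$ lie in $\cW[0,3]$ and $\Hom_\cU(P,P[i])=0$ for $i>0$.
\end{proof}

\section{Examples}

We now construct objects that are not $\sigma$-stable, first over an incidence algebra, and then on quotient singularities and flag varieties.

\subsection{Lens Spaces}

Fix an odd prime $\ell$ and a primitive $\ell$-th root of unity $\zeta$. Let $\Sigma$ be the lens space $L(\ell,1)$. This is a closed oriented $3$-manifold with universal cover $S^3$ and fundamental group $\bZ/\ell$. Choose a triangulation of $\Sigma$ with vertex set $[r]$, and let $\Delta$ be its poset of nonempty faces. For $\ell=3$ we can take $r=12$, see \cite{Lutz}. This fact is used only for the numerical bounds.

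Let $I$ be the incidence algebra of $\Delta$. We regard its modules as functors $V$ on $\Delta$, with maps $V(a) \to V(b)$ for $a \subseteq b$. The indecomposable projective $P_a$ has $P_a(b)=\bC$ when $a \subseteq b$, the indecomposable injective $I_a$ has $I_a(b)=\bC$ when $b \subseteq a$, and all their other values are zero. The algebra $I$ has finite global dimension, and the Serre functor $\mathbb S$ of $\Db(\mod I)=\Kb(\proj I)$ sends $P_a$ to $I_a$. Each character $\chi$ of $\pi_1(\Sigma)$ defines a rank one local system. Taking its sections over the open stars of the faces gives a module $E_\chi$, all of whose structure maps are invertible.

\begin{prop}\label{spherical}
The $E_\chi$ are pairwise Hom-orthogonal $3$-spherical objects of $\Db(\mod I)$, each with a projective resolution of length $3$.
\end{prop}

\begin{proof}
The simplicial boundary map defines a complex $C_3 \to C_2 \to C_1 \to C_0$ with
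\[
C_j=\bigoplus_{\dim a=j} E_\chi(a) \otimes P_a.
\]
Its value at a face $b$ is the chain complex of the closed simplex $b$ with coefficients in $E_\chi(b)$. Hence $C$ is a projective resolution of $E_\chi$. The complex $\Hom(C,E_\psi)$ is the cochain complex of $\Sigma$ with coefficients in the local system of $\chi^{-1}\psi$. Its cohomology is an isotypic component of $H^*(S^3,\bC)$, on which $\pi_1(\Sigma)$ acts trivially. Thus $\RHom(E_\chi,E_\psi)$ is $\bC \oplus \bC[-3]$ if $\chi=\psi$, and is zero otherwise.

The value of $\mathbb S C$ at $b$ is the chain complex spanned by the faces containing $b$, with coefficients in $E_\chi(b)$. This computes the local homology of $\Sigma$ at an interior point of $b$, which is one-dimensional and lies in degree $3$. The fundamental class of $\Sigma$ gives generators that are compatible as $b$ varies. Therefore $\mathbb S E_\chi \cong E_\chi[3]$.
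\end{proof}

Fix a nontrivial character $\chi$, put $E=E_\chi$, and let $\Phi$ be the spherical twist along $E$. This is an autoequivalence with $\Phi(E) \cong E[-2]$, and it fixes every object orthogonal to $E$ \cite{ST}. Serre duality gives $\RHom(E,P_a) \cong \bC[-3]$, so $X_a=\Phi(P_a)$ fits into a triangle
\begin{equation}\label{twist triangle}
E[-3] \to P_a \to X_a \to E[-2].
\end{equation}
In particular, $X_a$ is a complex of projectives with terms in degrees $-1,\ldots,2$.

From now on, $A$ denotes the incidence algebra of the poset of \emph{all} subsets of $[r]$. Its indecomposable projectives satisfy $\Hom(P_b,P_a)=\bC$ for $a \subseteq b$, and there are no other nonzero maps between them. Those indexed by $\Delta$ generate a copy of $\Kb(\proj I)$ inside $\Kb(\proj A)$, and we view the $X_a$ there. Let $\Delta'$ be the set of nonempty subsets of $[r]$ that are not faces.

\begin{prop}\label{cube}
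\begin{enumerate}
\item The complex $X_a$ is $\sigma$-stable if and only if $\sigma(\zeta)=\zeta$.
\item The objects $P_b$ $(b \in \Delta')$, $X_a$ $(a \in \Delta)$ and $P_\emptyset$, suitably ordered, form a full exceptional collection in $\Kb(\proj A)$.
\item The complex
\[
T_0=P_\emptyset[3] \oplus \bigoplus_{a \in \Delta} X_a[2] \oplus \bigoplus_{b \in \Delta'} P_b
\]
is silting, with terms in degrees $-3,\ldots,0$. If $\sigma(\zeta) \neq \zeta$, then $\add \sigma^*T_0 \neq \add T_0$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) If $\sigma(\zeta)=\zeta$, then $\sigma^*E \cong E$, and \eqref{twist triangle} shows that $X_a$ is $\sigma$-stable. Otherwise $\sigma^*E \cong E_\psi$ for some $\psi \neq \chi$, and so $\Phi$ fixes $\sigma^*E$. In this case
\begin{align*}
\RHom(X_a,E) &\cong \RHom(P_a,E[2]) \cong \bC[2],\\
\RHom(X_a,\sigma^*E) &\cong \RHom(P_a,\sigma^*E) \cong \bC.
\end{align*}
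Applying $\sigma^*$ to the first line gives $\RHom(\sigma^*X_a,\sigma^*E) \cong \bC[2]$. Comparing with the second line, we see that $\sigma^*X_a \ncong X_a$.

(2) List the projectives indexed by $\Delta'$, then those indexed by $\Delta$, each in order of decreasing cardinality, and finally $P_\emptyset$. Since nonempty subsets of faces are faces, this is a full exceptional collection. Applying $\Phi$ to the middle block keeps that block exceptional and does not change the subcategory it generates.

(3) By (2), $T_0$ generates, and maps between different blocks only go forwards. Each block has no self-extensions in nonzero degrees, because $\Phi$ is an equivalence. The remaining maps $T_0 \to T_0[i]$ with $i>0$ either start at some $P_b$, which lies in degree $0$, or end at $P_\emptyset[3+i]$. They vanish because $T_0$ has terms in degrees $-3,\ldots,0$. The last claim follows from (1) and Proposition \ref{stable is strong}.
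\end{proof}

\subsection{Quotient Singularities}

Let $G$ be a finite group of diagonal matrices in $\SL_d(\bC)$, acting on $S=\bC[[x_1,\ldots,x_d]]$. Each $c \in \bZ^d$ determines a character of $G$, namely the weight of the Laurent monomial $x^c$. We impose the following condition.
\begin{equation}\label{generic}
\text{If $c \in \{-1,0,1,2\}^d$ has a zero entry and trivial weight, then $c=0$.}
\end{equation}

The ring $S=\bigoplus_v S_v$ is graded by the character group of $G$, and $R=S^G=S_0$ is a normal Gorenstein domain. We let $\sigma$ act on the coefficients of power series. It preserves each $S_v$, so the $R$-module $S$ is strongly $\sigma$-stable.

The algebra $\Lambda=\End_R(S)$ is the skew group algebra, and it is an NCCR \cite{VdB}. Its modules are the graded $S$-modules. Its indecomposable projectives are the free modules $\widetilde P_v$ on one generator of degree $v$. For any character $o$, we have $\End(\widetilde P_o)=R$, and the functor $\Hom(\widetilde P_o,-) \colon \proj \Lambda \to \mod R$ is fully faithful. Moreover, $\Lambda$ is a symmetric $R$-order \cite[\S\S 2--3]{IR}, so that
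\begin{equation}\label{duality}
\RHom_R(\RHom_\Lambda(X,Y),R) \cong \RHom_\Lambda(Y,X)
\end{equation}
for all $X,Y \in \Kb(\proj \Lambda)$.

Assume that $d \geq r+6$. We identify a subset $a \subseteq [r]$ with its indicator vector in $\bZ^d$, and hence with a character. By \eqref{generic}, these $2^r$ characters are distinct. Let $e \in \Lambda$ be the sum of the idempotents of all the other characters, and put $Q=e\Lambda$.

\begin{lem}\label{koszul}
We have $\Lambda/\Lambda e\Lambda \cong A$, compatibly with $\sigma$, and the hypothesis of Proposition \ref{lifting} is satisfied.
\end{lem}

\begin{proof}
Fix $a \subseteq [r]$. Consider the regular sequence whose $i$-th member is $x_i^2$ if $i \in [r] \setminus a$, and is $x_i$ otherwise. Its Koszul complex on $\widetilde P_a$ resolves a module with basis the monomials $x^{b-a}$ for $a \subseteq b \subseteq [r]$, where $x^{b-a}$ lies in degree $b$. The $j$-th term of this complex is the sum of the $\widetilde P_{v(J)}$ over subsets $J \subseteq [d]$ of size $j$, where
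\[
v(J)_i=\begin{cases} 2 & \text{if } i \in J \cap [r],\\ 1 & \text{if } i \in J \setminus [r],\\ a_i & \text{if } i \notin J. \end{cases}
\]
Suppose that $1 \leq j \leq 5$, and let $b \subseteq [r]$. The vector $v(J)-b$ lies in $\{-1,0,1,2\}^d$, and its entries indexed by $J$ are positive. Since $d-r>5$, it also has a zero entry. By \eqref{generic}, $v(J)$ and $b$ are different characters, and so $\widetilde P_{v(J)} \in \add Q$.

The case $j=1$ shows that the module being resolved is $\widetilde P_a \otimes_\Lambda \Lambda/\Lambda e\Lambda$. The monomial bases then identify $\Lambda/\Lambda e \Lambda$ with $A$. Summing the Koszul complexes over all $a$ gives the required exact sequence.
\end{proof}

\begin{thm}\label{main}
Suppose that $d \geq r+6$ and that $G$ satisfies \eqref{generic}. Then there is a maximal Cohen--Macaulay $R$-module $M$ such that $\End_R(M)$ is an NCCR derived equivalent to $\Lambda$, and $M$ is not $\sigma$-stable when $\sigma$ is complex conjugation. Consequently, $M$ cannot be obtained from $S$ by iterated mutation, even up to additive closure.
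\end{thm}

\begin{proof}
Let $\sigma$ be complex conjugation, so that $\sigma(\zeta) \neq \zeta$. By Lemma \ref{koszul}, we can apply Proposition \ref{lifting} to the complex $T_0$ of Proposition \ref{cube}. We obtain a silting complex $T \in \Kb(\proj \Lambda)$ with $Q \in \add T$ and $\add F(T)=\add T_0$. Since $F$ commutes with $\sigma^*$, Proposition \ref{cube}(3) shows that
\begin{equation}\label{not stable}
\sigma^*T \ncong T.
\end{equation}

The complex $\RHom_\Lambda(T,T)$ has no cohomology in positive degrees. By \eqref{duality} it is isomorphic to its own $R$-dual, so it has none in negative degrees either. Thus $T$ is tilting, and $\Ext^i_R(\End(T),R)=0$ for $i>0$, which says that $\End(T)$ is maximal Cohen--Macaulay. It has finite global dimension, being derived equivalent to $\Lambda$.

Choose a summand $\widetilde P_o$ of $Q$, and set
\[
\Theta=\Hom(\widetilde P_o,-) \colon \Kb(\proj \Lambda) \to \mod R, \qquad M=\Theta(T).
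\]
As an $R$-module, $M$ is a nonzero summand of $\End(T)$. It is therefore maximal Cohen--Macaulay, and in particular reflexive. We also have $\Theta(\sigma^*T) \cong \sigma^*M$. We claim that
\begin{equation}\label{ff}
\Theta \colon \Hom(X,Y) \to \Hom_R(\Theta X,\Theta Y) \ \text{ is bijective for } X,Y \in \{T,\sigma^*T\}.
\end{equation}

Let $\fm$ be the maximal ideal of $R$, and let $V$ be the punctured spectrum. For $\fp \in V$ we have $A_\fp=0$, so $Q_\fp$ is a projective generator for $\Lambda_\fp$. Since $\Hom(Q,T[i])$ and $\Hom(T,Q[i])$ vanish for $i \neq 0$, the complex $T_\fp$ is isomorphic to a module of finite projective dimension with no higher extensions into $\Lambda_\fp$. Such a module is projective. The same applies to $\sigma^*T$. Hence the complex $C=\RHom_\Lambda(X,Y)$ restricts to a sheaf in degree $0$ on $V$, and the map in \eqref{ff} is an isomorphism on $V$.

It remains to see that both sides of \eqref{ff} agree with their sections over $V$. For the right hand side, this holds because it has depth at least two. For the left hand side, local duality and \eqref{duality} show that $H^i_\fm(C)$ is Matlis dual to $\Hom(Y,X[d-i])$. This vanishes for $i=0,1$, by Proposition \ref{lifting}(2) when $X \neq Y$ and by the silting property when $X=Y$. The triangle $\mathrm R\Gamma_\fm(C) \to C \to \mathrm R\Gamma(V,C)$ now identifies $H^0(C)=\Hom(X,Y)$ with its sections over $V$, which proves the claim.

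Taking $X=Y=T$ in \eqref{ff} shows that $\End_R(M) \cong \End(T)$ is an NCCR. If $M$ were $\sigma$-stable, then \eqref{ff} would lift an isomorphism $M \cong \sigma^*M$ to an isomorphism $T \cong \sigma^*T$, contradicting \eqref{not stable}. The last statement follows from Proposition \ref{IW stable}, because $S$ is strongly $\sigma$-stable.
\end{proof}

\begin{cor}\label{main cor}
For every $d \geq 18$, each of the following rings has two NCCRs that are not connected by mutations.
\begin{enumerate}
\item The hypersurface $\bC[[y_1,\ldots,y_d,z]]/(z^3-y_1\cdots y_d)$.
\item The isolated cyclic quotient singularity $\frac1m(1,4,\ldots,4^{d-1})$, where $m=(4^d-1)/3$.
\end{enumerate}
\end{cor}

\begin{proof}
Take $\ell=3$ and $r=12$. By Theorem \ref{main}, we only need to check \eqref{generic}.

(1) Let $G$ consist of the diagonal matrices $g \in \SL_d(\bC)$ with $g^3=1$. Then $x^c$ has trivial weight exactly when the entries of $c$ are all congruent modulo $3$. This gives \eqref{generic}, and it shows that $R$ is the stated hypersurface, with $y_i=x_i^3$ and $z=x_1 \cdots x_d$.

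(2) The weights sum to $m$ and are coprime to $m$, so $G \subseteq \SL_d(\bC)$ and the singularity is isolated. If $c \in \{-1,0,1,2\}^d$ has trivial weight, then $\sum_i c_i4^{i-1}=tm$ for some integer $-1 \leq t \leq 2$. Thus $\sum_i (c_i-t)4^{i-1}=0$ with $|c_i-t| \leq 3$, which forces $c_i=t$ for all $i$. If $c$ has a zero entry, then $c=0$.
\end{proof}

The rank one reflexive $R$-modules are the $S_v$, and these are $\sigma$-stable. Hence the two NCCRs remain disconnected if we also allow the operations $M \mapsto M^\vee$ and $M \mapsto (M \otimes_R S_v)^{\vee\vee}$.

\subsection{Flag Varieties}

To transfer Proposition \ref{cube} to a variety, it suffices to find the algebra $A$ as a block of consecutive objects in a full exceptional collection.

\begin{thm}\label{flags}
Let $n \geq 3r$. Then $\Fl_n$ has full exceptional collections $\cE$ and $\cE'$ with $\Fix(\cE)=\Aut(\bC)$ and $\Fix(\cE')=\Aut(\bC/\bQ(\zeta))$.
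\end{thm}

\begin{proof}
First let $\cV$ be a vector bundle of rank three on a smooth projective variety $Z$, and let $p \colon \Fl(\cV) \to Z$ be its bundle of complete flags $V_1 \subset V_2 \subset V_3=\cV$. Put $L_i=V_i/V_{i-1}$ and $\omega=L_2 \otimes L_3^{-1}$, and define
\[
(N_1,\ldots,N_6)=(L_3^{-2},\ L_3^{-1},\ \cO,\ \omega,\ \omega \otimes L_3,\ \omega \otimes L_3^{2}).
\]
Forgetting $V_1$ makes $\Fl(\cV)$ a $\bP^1$-bundle over a $\bP^2$-bundle over $Z$. The line bundles $\omega$ and $L_3$ have degree one on the respective fibres. Applying Orlov's projective bundle theorem \cite{Orlov} twice, we see that the categories $p^*\Db(Z) \otimes N_u$ form a semiorthogonal decomposition of $\Db(\Fl(\cV))$. On the other hand, $\omega$ is the relative canonical bundle of the $\bP^1$-bundle that forgets $V_2$. Therefore
\begin{equation}\label{pushforward}
\mathrm Rp_*(N_v \otimes N_u^{-1}) \cong \begin{cases} 0 & \text{if } v<u,\\ \cO_Z & \text{if } v=u,\\ \cO_Z[-1] & \text{if } (u,v)=(3,4). \end{cases}
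\end{equation}

Now let $Z$ be the variety of partial flags
\[
V_3 \subset V_6 \subset \cdots \subset V_{3r} \subset V_{3r+1} \subset \cdots \subset V_n=\bC^n.
\]
It has a full exceptional collection $(Z_1,\ldots,Z_m)$ defined over $\bQ$ \cite{Kapranov}. The projection $q \colon \Fl_n \to Z$ is the fibre product of the $r$ flag bundles $\Fl(V_{3i}/V_{3i-3})$. Hence $\Db(\Fl_n)$ is generated by the objects
\[
G_{s,u}=q^*Z_s \otimes (N_{u_1} \boxtimes \cdots \boxtimes N_{u_r}), \qquad s \in [m],\ u \in [6]^r.
\]
By \eqref{pushforward} and the K\"unneth formula, $\RHom(G_{s,u},G_{t,v})$ vanishes unless $u \leq v$ in every coordinate. If $u=v$, or if $u \leq v$ both lie in the cube $\{3,4\}^r$, then
\begin{equation}\label{cube homs}
\RHom(G_{s,u},G_{t,v}) \cong \RHom(Z_s,Z_t)\bigl[-\textstyle\sum_i(v_i-u_i)\bigr].
\end{equation}

Choose a linear extension of the order on $[6]^r$ that begins with the $u \leq (4,\ldots,4)$ outside the cube, continues with the cube, and ends with the remaining $u$. Outside the cube, order the $G_{s,u}$ by $u$ and then by $s$. Inside the cube, order them by $s$ and then by $u$. The formulas above show that this is a full exceptional collection $\cE$. It is defined over $\bQ$, and the objects $G_{1,u}$ with $u \in \{3,4\}^r$ are consecutive in it.

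For $a \subseteq [r]$, let $G_a=q^*Z_1 \otimes (K_1 \boxtimes \cdots \boxtimes K_r)$, where $K_i=\cO$ for $i \in a$ and $K_i=\omega[1]$ otherwise. These are shifts of the consecutive objects just mentioned. By \eqref{cube homs}, $\RHom(G_b,G_a)$ is $\bC$ when $a \subseteq b$, and it is zero otherwise. Generators are given by external products of identity maps and the canonical maps $\cO \to \omega[1]$, and these generators are closed under composition. Thus $\bigoplus_a G_a$ is a tilting object of the subcategory it generates, with endomorphism algebra $A$. This subcategory is therefore equivalent to $\Kb(\proj A)$. The equivalence is defined over $\bQ$, so it commutes with every $\sigma^*$.

Replace this block of $\cE$ with the collection in Proposition \ref{cube}(2). The result is a full exceptional collection $\cE'$, and Proposition \ref{cube}(1) computes $\Fix(\cE')$.
\end{proof}

\begin{cor}\label{flag cor}
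For $n \geq 36$, the full exceptional collections on $\Fl_n$ form more than one braid orbit, and $\Stab(\Fl_n)$ is disconnected. Moreover, for any $t$, there are more than $t$ braid orbits and more than $t$ components once $n$ is sufficiently large.
\end{cor}

\begin{proof}
The first statement follows from Theorem \ref{flags} with $\ell=3$ and $r=12$, together with Proposition \ref{fix invariant}. For the second, apply Theorem \ref{flags} to $t$ different odd primes $\ell$. The resulting groups $\Aut(\bC/\bQ(\zeta))$ are distinct proper subgroups of $\Aut(\bC)$.
\end{proof}

\begin{thebibliography}{CHS}

\bibitem[AI]{AI} T.~Aihara and O.~Iyama, \emph{Silting mutation in triangulated categories}, J. Lond. Math. Soc. (2) \textbf{85} (2012).

\bibitem[AD]{AD} J.~August and A.~Dugas, \emph{Silting and tilting for weakly symmetric algebras}, Algebr. Represent. Theory \textbf{26} (2023).

\bibitem[BP]{BP} A.~Bondal and A.~Polishchuk, \emph{Homological properties of associative algebras: the method of helices}, Izv. Ross. Akad. Nauk Ser. Mat. \textbf{57} (1993).

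\bibitem[B]{Bridgeland} T.~Bridgeland, \emph{Stability conditions on triangulated categories}, Ann. of Math. (2) \textbf{166} (2007).

\bibitem[CHS]{CHS} W.~Chang, F.~Haiden and S.~Schroll, \emph{Braid group actions on branched coverings and full exceptional sequences}, arXiv:2301.04398.

\bibitem[D]{Dugas} A.~Dugas, \emph{Some algebras that are not silting connected}, preprint (2019).

\bibitem[H]{Hara} W.~Hara, \emph{Non-commutative crepant resolution of minimal nilpotent orbit closures of type A and Mukai flops}, Adv. Math. \textbf{318} (2017).

\bibitem[HH]{HH} W.~Hara and Y.~Hirano, \emph{Mutations of noncommutative crepant resolutions in geometric invariant theory}, Selecta Math. (N.S.) \textbf{30} (2024).

\bibitem[HN]{HN} A.~Higashitani and Y.~Nakajima, \emph{Conic divisorial ideals of Hibi rings and their applications to non-commutative crepant resolutions}, Selecta Math. (N.S.) \textbf{25} (2019).

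\bibitem[IR]{IR} O.~Iyama and I.~Reiten, \emph{Fomin--Zelevinsky mutation and tilting modules over Calabi--Yau algebras}, Amer. J. Math. \textbf{130} (2008).

\bibitem[IW]{IW} O.~Iyama and M.~Wemyss, \emph{Maximal modifications and Auslander--Reiten duality for non-isolated singularities}, Invent. Math. \textbf{197} (2014).

\bibitem[IY]{IY} O.~Iyama and D.~Yang, \emph{Silting reduction and Calabi--Yau reduction of triangulated categories}, Trans. Amer. Math. Soc. \textbf{370} (2018).

\bibitem[K]{Kapranov} M.~Kapranov, \emph{On the derived categories of coherent sheaves on some homogeneous spaces}, Invent. Math. \textbf{92} (1988).

\bibitem[L]{Lutz} F.~H.~Lutz, \emph{Triangulated manifolds with few vertices: combinatorial manifolds}, arXiv:math/0506372.

\bibitem[M]{Macri} E.~Macr\`i, \emph{Stability conditions on curves}, Math. Res. Lett. \textbf{14} (2007).

\bibitem[N]{Nord} A.~Nordskova, \emph{Disconnected $\Stab(X)$ and infinitely many braid group orbits}, arXiv:2607.25391.

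\bibitem[O]{Orlov} D.~Orlov, \emph{Projective bundles, monoidal transformations, and derived categories of coherent sheaves}, Izv. Ross. Akad. Nauk Ser. Mat. \textbf{56} (1992).

\bibitem[OY]{OY} G.~Ouchi and T.~Yoshida, \emph{Disconnectedness of stability manifolds and their geometric loci, and separation of braid orbits of semiorthogonal decompositions}, arXiv:2610.41344.

\bibitem[ST]{ST} P.~Seidel and R.~Thomas, \emph{Braid group actions on derived categories of coherent sheaves}, Duke Math. J. \textbf{108} (2001).

\bibitem[V]{VdB} M.~Van den Bergh, \emph{Non-commutative crepant resolutions}, in: The legacy of Niels Henrik Abel, Springer, 2004.

\bibitem[W]{Wemyss} M.~Wemyss, \emph{Flops and clusters in the homological minimal model programme}, Invent. Math. \textbf{211} (2018).

\end{thebibliography}

\end{document}
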